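\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\no}{\noindent}

\begin{document}

\title{Landen Transformations and the Integrals that Admit Them}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 33; Secondary 14D07, 14G35}

\begin{abstract}
We prove that an integral of an algebraic function, in any number of variables and parameters, has a Landen transformation without algebraic invariants only if it is of Shimura type. The same holds for the semisimple part of any system with regular singularities. We also show that no superlinearly convergent algebraic iteration computes an elementary transcendental function near a fixed point. In this sense the rational Landen algorithm has no extension to the half-line.
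\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a domain in $\C^n$ with coordinates $x=(x_1,\dots,x_n)$. Let $\Phi:U\to U$ be a holomorphic map whose components are algebraic functions and whose Jacobian is not identically zero. We call $\Phi$ a {\em Landen transformation} of a holomorphic function $I$ on $U$ if
\begin{equation}\label{landen}
I,\quad I\circ\Phi,\quad I\circ\Phi^2,\ \dots\quad\text{are algebraically dependent over }\C(x).
\end{equation}
The basic case is $I\circ\Phi=I$, as for the complete elliptic integral under $(a,b)\mapsto((a+b)/2,\sqrt{ab})$. Condition (\ref{landen}) also allows algebraic multipliers, additive terms and systems of equations. Our aim is to decide which integrals have such a transformation.

An {\em invariant} of $\Phi$ is a nonconstant algebraic function $\psi$, meromorphic on $U$, with $\psi\circ\Phi=\psi$. It is a parameter that the iteration never changes. Since the identity map preserves every integral, the question has to be asked for maps without invariants.

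Integrals of algebraic functions, of any dimension, that depend algebraically on $x$ are {\em periods}. In Section \ref{sec-mon} we attach to a period a Lie algebra $\h$, a homogeneous space $\check D$, and a multivalued {\em period map} $\tau$ with values in $\check D$. For the elliptic integral, $\h=\mathfrak{sl}_2$ and $\tau$ is the ratio of two periods. We say that $\tau$ is {\em dominant} if its image has nonempty interior. The result of Section \ref{sec-per} is:
\begin{quote}
{\em If a period has a Landen transformation without invariants, then its period map is dominant. The converse holds when $\h$ is semisimple.}
\end{quote}
Dominance confines the Hodge types of $\h$ to
\begin{equation}\label{types}
(-1,1),\ (0,0),\ (1,-1);\qquad (-1,0),\ (0,-1);\qquad (-1,-1).
\end{equation}
This is the list in the definition of a mixed Shimura variety \cite{pink}. Its three parts describe a Hermitian symmetric domain, a family of abelian varieties and a torus.

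In Section \ref{sec-fuchs} the function $I$ need not be an integral. It is only assumed to solve a linear differential system with regular singularities. We prove that the semisimple part of its monodromy is nevertheless arithmetic: it is pulled back from a Shimura variety $\Gamma\backslash D$ by a dominant algebraic map, and this map carries $\Phi$ to a Hecke correspondence.

Section \ref{sec-half} concerns the speed of convergence, and there invariants are allowed. We show that a function computed near a fixed point by a superlinearly convergent algebraic iteration, in any number of variables, is either algebraic or not elementary. In particular no such iteration evaluates $\int_0^\infty R(z)\,dz$ for all rational functions $R$ of a given degree.

Examples appear in Section \ref{sec-ex}. One of them is the multiple integral of the general rational function whose denominator is a power of a form of degree $d$ in $N$ variables. When this integral is transcendental, it has a Landen transformation without invariants exactly for
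\[
(N,d)=(3,3),\ (3,4),\ (4,4),\ (6,3).
\]

Several questions stay open. We do not treat irregular singularities, we control the radical of the monodromy only for periods, and we prove the converse only for semisimple $\h$. Section \ref{sec-half} says nothing about initial data that stay away from the fixed points.

\medskip
\no{\bf Some history}. The transformation of Landen and Gauss \cite{agm} was extended to curves of genus $2$ by Richelot. Donagi and Livn\'e \cite{donagi} treated genus $3$ and showed that their construction stops there. Koike and Shiga \cite{koike} found an analogue on a Picard modular surface. Boros and Moll \cite{boros} constructed Landen transformations for even rational functions on the half-line and left the odd case open. Convergence was proved in \cite{hubbard}, and the whole line was treated by Manna and Moll; see \cite{survey}. The problem of deciding which functions are limits of algebraic mean iterations was put forward by J. and P. Borwein \cite{agm,way}.

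Earlier results in the converse direction include Margulis' criterion \cite{margulis}, by which an irreducible lattice with dense commensurator is arithmetic, and its application to \'etale correspondences of curves \cite{smoch}. Hecke-stable subvarieties of a given Shimura variety are studied in \cite{edix}. Functional equations in one variable with rational $\Phi$ are treated in \cite{singer,dvfm}. Here the number of variables is arbitrary, $\Phi$ may ramify, and no lattice or Shimura variety is given in advance.

The use of jets in Section \ref{sec-per} follows Gromov's open-dense theorem \cite{gromov}. The route from harmonic maps to integrality and Hodge structures in Section \ref{sec-fuchs} comes from \cite{gs,simpson,zuo}. The differential forms in Section \ref{sec-half} are those of Ax \cite{ax} and Rosenlicht \cite{ros}.

\section{The monodromy algebra}\label{sec-mon}

In this section we translate (\ref{landen}) into a statement about local systems.

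Fix $x_0\in U$ and a path in $U$ from $x_0$ to $\Phi(x_0)$. A multivalued function $f$ is identified with its germ at $x_0$. We write $\sigma f$ for the result of continuing $f$ along the path and composing with $\Phi$. Only finitely many branch loci enter any one argument, and we move the point and the path slightly to avoid them.

\begin{Lem}\label{const}
If $\Phi$ has no invariants, then an algebraic function $\psi$ with $\sigma^k\psi=\psi$ for some $k\ge1$ is constant.
\end{Lem}

\begin{proof}
The minimal polynomial of $\psi$ over the field of meromorphic functions on $U$ is fixed by $\sigma^k$. Its coefficients are algebraic functions, because its roots are. If $c$ is one of them, the symmetric functions of $c,\sigma c,\dots,\sigma^{k-1}c$ are fixed by $\sigma$ and hence constant. So $c$ is constant, and so is $\psi$.
\end{proof}

A {\em model} is a connected quasi-projective variety $X$, \'etale over $\C^n$, with a chosen point above $x_0$. We freely pass to a {\em larger} model, that is, one with an \'etale map to $X$. This replaces monodromy groups by subgroups of finite index. For each $X$ there is a model $Y$ with \'etale maps
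\begin{equation}\label{corr}
p_1,p_2:Y\to X,\qquad p_1^*\psi=\psi,\quad p_2^*\psi=\sigma\psi\quad\text{for }\psi\in\C(X).
\end{equation}
For a local system $\V$ on $X$ put $\sigma\V:=p_2^*\V$. The sign $\cong$ means isomorphic on some larger model.

A complex local system $\V$ is the system of solutions of a unique algebraic connection with regular singularities \cite{deligne}. Let $K(\V)$ be the field of germs that are algebraic over $x$ and the entries of a fundamental matrix. It has finite transcendence degree. A function in some $K(\V)$ is called {\em Fuchsian}.

Let $G$ be the Zariski closure of the monodromy group, which we may take to be connected, and let $\g(\V)$ be its Lie algebra. Since the singularities are regular, $G$ is the differential Galois group. Thus $\g(\V)$ acts faithfully on $K(\V)$ by derivations. The map
\begin{equation}\label{onto}
\g(\V\oplus\W)\to\g(\V)
\end{equation}
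is onto, and the functions annihilated by its kernel are those of $K(\V)$.

For a finite set $\F\subset K(\V)$ let $\g(\F)$ be the quotient of $\g(\V)$ by the largest ideal that annihilates $\F$. The adjoint action makes it a local system of Lie algebras. By (\ref{onto}) it does not depend on $\V$. It depends on $\F$ only through the algebraic closure of $\C(x,\F)$. We call $\F$ {\em stable} if this closure is the same for $\F$ and $\sigma\F$.

\begin{Lem}\label{stable}
If $\Phi$ is a Landen transformation of a Fuchsian function $I$, then $\{I,\sigma I,\dots,\sigma^rI\}$ is stable for some $r$. Every stable set satisfies $\sigma\g(\F)\cong\g(\F)$.
\end{Lem}

\begin{proof}
Choose $r$ so that $\sigma^rI$ is algebraic over $\C(x,I,\dots,\sigma^{r-1}I)$, and let $\F$ be the set in the statement. Then $\sigma\F$ is algebraic over $\C(x,\F)$, and the fields $\C(x,\F)$ and $\C(x,\sigma\F)$ have the same transcendence degree. This proves the first claim. For the second, computing $\g(\sigma\F)$ from $\sigma\V$ gives $\sigma\g(\F)$.
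\end{proof}

\no{\bf The period map}. By a {\em variation} we mean an admissible, graded-polarizable variation of integral mixed Hodge structures; see \cite{peters}. Its Hodge bundles $F^p$ are algebraic. A {\em period} is an element of $K(\V)$ for some variation $\V$. The relative cohomology of an algebraic family is a variation on a dense open set of the base. Hence integrals of algebraic forms over cycles, or over chains with boundary in an algebraic subvariety, are periods.

We use the following consequences of the theorem of the fixed part, due to Deligne and Andr\'e \cite{andre}; see also \cite{gao}.
\begin{itemize}
\item The algebra $\g=\g(\V)$ is a rational subvariation of $W_0\operatorname{End}\V$.
\item The quotient $\g/W_{-1}\g$ is semisimple.
\item On the universal cover $\tilde X$, the Hodge filtration moves in a single orbit of $G(\C)$.
\end{itemize}
The stabilizer of the filtration has Lie algebra $F^0\g$. It is connected, being an extension of a parabolic subgroup by a unipotent group.

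For $\F\subset K(\V)$, let $\mathfrak n$ be the largest ideal of $\g$ that annihilates $\F$ and is a rational subvariation. Define
\[
\h=\h(\F):=\g/\mathfrak n .
\]
Then $\g(\F)$ is a quotient of $\h_\C$. Let $H$ be the simply connected complex algebraic group with Lie algebra $\h_\C$; its radical is unipotent. Let $P$ be the connected subgroup with Lie algebra $F^0\h$ at $x_0$, and put $\check D:=H/P$. The orbit above projects onto $\check D$, and we obtain the period map
\[
\tau:\tilde X\to\check D .
\]
It is equivariant for the monodromy, so its image is Zariski dense.

\begin{Lem}\label{equiv}
Let $\F$ be a stable set of periods. There are an automorphism $\alpha$ of $\h$, defined over $\Q$, and an $\alpha$-equivariant algebraic automorphism $g$ of $\check D$ such that
\begin{equation}\label{hecke}
\sigma\tau=g\circ\tau .
\end{equation}
\end{Lem}

\begin{proof}
For variations $\V$ and $\W$ the map (\ref{onto}) is a morphism of variations. Its kernel is therefore a rational subvariation, and it annihilates $K(\V)$. So the triple $(\h,\check D,\tau)$ is the same for $\V$ and for $\V\oplus\W$. It follows that the triple depends, up to isomorphism, only on the algebraic closure of $\C(x,\F)$. The triple of $\sigma\F$, computed from $\sigma\V$, is $(\h,\check D,\sigma\tau)$. The pair $(\alpha,g)$ is the isomorphism between the two.
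\end{proof}

\section{The case of periods}\label{sec-per}

In this section we show that the single symmetry (\ref{hecke}) forces the image of $\tau$ to fill an open set.

\begin{Thm}\label{main}
Assume that $\Phi$ has no invariants. Then the period map of every stable set of periods is dominant, and all Hodge types of $\h$ occur in {\rm(\ref{types})}. Both conclusions hold for any period $I$ that has $\Phi$ as a Landen transformation.
\end{Thm}

\begin{proof}
Consider all pairs formed by an automorphism $\alpha$ of $\h_\C$ and an $\alpha$-equivariant automorphism of $\check D$. They form a linear algebraic group, namely the normalizer of $P$ in $H\rtimes\operatorname{Aut}\h_\C$ modulo $P$, which acts algebraically on $\check D$. Let $E$ be the Zariski closure of the subgroup generated by the image of $H$ and the pair of Lemma \ref{equiv}. We regard its Lie algebra $\mathfrak e$ as a space of vector fields on $\check D$.

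Let $r$ be the generic rank of $\tau$ and let $\tilde X^\circ$ be the connected open set where it is attained. A small neighborhood of $y\in\tilde X^\circ$ maps onto a submanifold $S_y$ of dimension $r$.

{\em Step 1}. Let $j_k(y)$ be the $k$-jet of $S_y$ at $\tau(y)$. It is a point of the algebraic variety of $k$-jets of $r$-dimensional submanifolds of $\check D$. The Zariski closure $Z_k$ of the image of $j_k$ is irreducible, and the image of any nonempty open set is Zariski dense in it. It is stable under the monodromy. It is stable under $g$ because $\sigma j_k=g\circ j_k$. Hence $E$ acts on $Z_k$.

Let $R$ be an $E$-invariant rational function on $Z_k$. As the Hodge bundles are algebraic, $R\circ j_k$ is a rational expression in the entries of a fundamental matrix, with coefficients in $\C(X)$. It is fixed by the monodromy, so it lies in $\C(X)$. It is also fixed by $\sigma$, so it is constant by Lemma \ref{const}. Thus $R$ is constant. Rational invariants separate generic orbits, by a theorem of Rosenlicht, and therefore $E$ has an open orbit in $Z_k$.

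{\em Step 2}. Choose $y$, outside countably many proper analytic subsets, so that $j_k(y)$ lies in the open orbit for every $k$. Let $v$ be a tangent vector at $y$. For each $k$, consider the fields $\xi\in\mathfrak e$ whose prolongation at $j_k(y)$ equals $dj_k(v)$. They form a nonempty affine subspace of $\mathfrak e$. These subspaces decrease with $k$, so some $\xi$ belongs to all of them.

Write $S_y$ as a graph $w=\varphi(z)$, write $\xi=a\,\partial_z+b\,\partial_w$, and put $c(z)=b-a\cdot\partial_z\varphi$ along the graph. The $k$-th prolongation of $\xi$ is the sum of a vector tangent to the lift of $S_y$ and a vertical vector whose components are the derivatives of $c$ of order at most $k$. So $c$ vanishes to infinite order at $\tau(y)$. Therefore $\xi$ is tangent to $S_y$, and its value at $\tau(y)$ is $d\tau(v)$.

Let $\mathfrak s\subset\mathfrak e$ be the Lie algebra of fields tangent to $S_y$. By analytic continuation it is the same for all $y\in\tilde X^\circ$. It is thus normalized by the monodromy, and hence by $H$. So $\mathfrak s$ spans an $H$-invariant foliation of $\check D$ of dimension $r$, and $S_y$ is open in a leaf.

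{\em Step 3}. The leaves of such a foliation are the translates of $Q/P$, for a connected Lie subgroup $Q\supset P$. Let $\mathfrak q\supset\mathfrak p$ be the Lie algebras. Their images in $\h/W_{-1}\h$ are parabolic, so
\[
\mathfrak q=\mathfrak p+[\mathfrak q,\mathfrak q]+(\mathfrak q\cap W_{-1}\h).
\]
Each term is an algebraic Lie algebra, so $Q$ is algebraic. The Zariski closure of $S_y$ therefore has dimension $r$. This closure is $Z_0=\check D$, and so $\tau$ is dominant.

By Griffiths transversality $d\tau$ takes its values in $F^{-1}\h/F^0\h$. Hence $\h_\C=F^{-1}\h$. Every Hodge type $(p,q)$ of $\h$ then has $p,q\ge-1$ and $p+q\le0$, which gives (\ref{types}).

Finally, $I$ belongs to a stable set $\F$ by Lemma \ref{stable}, and the triple of $I$ is a quotient of the triple of $\F$.
\end{proof}

\no{\bf Note}. Suppose that $I\circ\Phi=I$ and that $\h(I)_\C$ is simple, but allow $\Phi$ to have invariants. Steps 1 and 2 still apply to vectors $v$ on which the differentials of all invariants vanish. In this case $\mathfrak s$ is an ideal of $\h_\C$. So either $\tau$ is dominant, or $\tau$ is locally a function of the invariants alone.

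\begin{Cor}\label{shimura}
Suppose that $\h$ is semisimple and $\tau$ is dominant. Then $\tau$ takes its values in a Hermitian symmetric domain $D\subset\check D$. On a suitable model the monodromy group $\Gamma$ of $\h$ is arithmetic, and $\tau$ induces a dominant algebraic map $X\to\Gamma\backslash D$. For a stable set, the map $g$ of {\rm(\ref{hecke})} is the action of $\alpha\in\operatorname{Aut}\h_\Q$ on $D$, so it defines a Hecke correspondence.
\end{Cor}

\begin{proof}
The variation $\h$ has weight $0$ and types $(-1,1),(0,0),(1,-1)$. Its polarization is invariant under the monodromy, hence under $H$. These are Deligne's conditions for the real orbit $D$ to be Hermitian symmetric \cite[\S1.1]{corvallis}. The monodromy preserves a lattice, so on a larger model it lies in a torsion-free arithmetic group $\Gamma'$. The map $X\to\Gamma'\backslash D$ is algebraic by Borel's theorem \cite{borel}. It is dominant, so $\Gamma$ has finite index in $\Gamma'$, and we may take $\Gamma'=\Gamma$. A point of the flag variety $\check D$ is determined by its stabilizer, so $g$ is determined by $\alpha$.
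\end{proof}

We now prove the converse.

\begin{Thm}\label{converse}
Let $I$ be a period with $\h$ semisimple and $\tau$ dominant. Then on a suitable domain $U$ it has a Landen transformation without invariants.
\end{Thm}

\begin{proof}
Consider the maximal $\Q$-tori $T$ of the adjoint group with $T(\R)$ compact. Their fixed points are dense in $D$. Choose one of the form $\tau(x_*)$, where $I$ is holomorphic and $\tau$ is a submersion at $x_*$. Choose $g\in T(\Q)$ of infinite order in every simple real factor. This is possible because $T(\Q)$ is dense in $T(\R)$ and the finite orders that occur are bounded.

Near $x_*$ take algebraic coordinates $(y,w)$, where $y$ is the image in $\Gamma\backslash D$ and $w(x_*)=0$. Let $y$ range over a small ball of $D$ centered at $\tau(x_*)$, let $w$ range over a polydisc, and define
\[
\Phi(y,w):=(gy,\ w_1/2,\ w_2/3,\ w_3/5,\ \dots),
\]
with distinct primes in the denominators. Since $g$ commensurates $\Gamma$, this map is algebraic and $\sigma\h\cong\h$. All the functions $I\circ\Phi^k$ then lie in $K(\h)$, so (\ref{landen}) holds.

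Let $\psi$ be algebraic and meromorphic with $\psi\circ\Phi=\psi$. Write it as a quotient of power series in $w$, and let $k\to\infty$ in $\psi\circ\Phi^k=\psi$ along a sequence with $g^k\to1$. Distinct monomials in $w$ decay at distinct rates, so $\psi$ depends only on $y$.

The minimal polynomial of $\psi$ over the field of automorphic functions of all levels is fixed by $g$. The symmetry group of each coefficient is closed and contains $g$ and a Zariski dense arithmetic group. Its Lie algebra is thus an ideal. The powers of $g$ lie in a compact torus, so this ideal projects nontrivially to every simple factor. Hence the coefficients are constant, and so is $\psi$.
\end{proof}

\section{The Fuchsian case}\label{sec-fuchs}

In this section no Hodge structure is given. We show that the Landen transformation produces one.

\begin{Thm}\label{fuchs}
Let $\Phi$ be a Landen transformation, without invariants, of a Fuchsian function $I$. Then there are a semisimple Lie algebra $\h$ over $\Q$ with Hermitian symmetric domain $D$, an arithmetic group $\Gamma\subset\operatorname{Aut}\h_\Q$, a model $X$ and a holomorphic map $\tau:\tilde X\to D$ with monodromy group $\Gamma$, such that:
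\begin{enumerate}
\item the induced map $X\to\Gamma\backslash D$ is algebraic and dominant;
\item $\sigma\tau=g\circ\tau$ for some $g\in\operatorname{Aut}\h_\Q$;
\item the largest semisimple quotient of $\g(I)$ is, as a local system of Lie algebras, a direct factor of $\h_\C$.
\end{enumerate}
\end{Thm}

We quote three results on representations of $\pi_1(X)$, for $X$ smooth and quasi-projective.

\smallskip
\no{\bf (A)} \cite{bddm,dm}. Let $k$ be a finite extension of $\Q_p$. To a semisimple representation $\rho$ in $GL_r(k)$ is attached a finite set of multivalued algebraic $1$-forms, which become logarithmic forms on a generically finite cover of $X$. This set is compatible with pull-back by morphisms of smooth varieties. All the forms vanish if and only if $\rho$ has bounded image.

\smallskip
\no{\bf (B)} \cite{simpson,tmoch,dy}. Scaling the Higgs field by $t>0$ deforms a semisimple complex representation $\rho=\rho_1$ along a continuous path $\rho_t$ in the character variety. The deformation commutes with pull-back and with determinants. If $\rho_t$ is constant near $t=1$, then $\rho$ underlies a polarizable complex variation of Hodge structure.

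\smallskip
\no{\bf (C)} \cite[proof of Theorem 5]{simpson}. Let $\rho$ be irreducible with algebraic integer traces. If all its Galois conjugates underlie polarizable complex variations, then $\rho$ is a complex direct summand of a polarizable variation of pure integral Hodge structures.

\smallskip
For the rest of the section $\Phi$ has no invariants. Call a local system {\em adjoint} if its fiber is an absolutely simple Lie algebra and its monodromy is Zariski dense in the adjoint group. By Schur's lemma there is at most one isomorphism of Lie algebras between two adjoint systems. In particular, one that exists on a larger model descends to the original model.

\begin{Lem}\label{bounded}
Let $\rho:\pi_1(X)\to GL_r(k)$ satisfy $\sigma\rho\cong\rho$, and suppose that the Zariski closure of its image has semisimple identity component. Then $\rho$ is bounded.
\end{Lem}

\begin{proof}
Suppose not. After enlarging $X$ and $k$, the Lie algebra of the Zariski closure is a sum of adjoint systems, permuted by $\sigma$. One of them, $\LL$, is unbounded. Lemma \ref{const} applies to all powers of $\sigma$, so we may assume $\sigma\LL\cong\LL$. On a larger model, (A) gives logarithmic forms $\lambda_1,\dots,\lambda_m$, not all zero, that are permuted by $\sigma$. Passing to a power again, we have $p_1^*\lambda_i=p_2^*\lambda_i$ in (\ref{corr}).

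{\em Step 1}. Let $A$ be the quotient of the quasi-Albanese variety of $X$ by the largest semiabelian subvariety on which all the $\lambda_i$ vanish. Let $a:X\to A$ be the natural map. The $\lambda_i$ come from invariant forms on $A$, and $a\circ p_2-a\circ p_1$ pulls these back to zero. They therefore vanish on the subgroup generated by the differences of the values of this map. That subgroup is trivial by the choice of $A$, so
\[
a\circ p_2=a\circ p_1+c\qquad\text{for some }c\in A .
\]
Let $A'$ be the Zariski closure of $\Z c$. The map $X\to A/A'$ is fixed by $\sigma$, hence constant. The differences of points of $a(X)$ generate $A$, so $A'=A$. The closure of $a(X)$ is stable under translation by $c$, so $a$ is dominant.

{\em Step 2}. Shrink $X$ so that $a$ is a topological fibration $X\to X_1$ with smooth connected fibers, followed by a finite \'etale cover of an open set $A^\circ\subset A$. Let $\Delta$ be the monodromy group of $\LL$ and $\Delta_0$ the normal subgroup coming from a fiber. By (A), $\Delta_0$ is bounded.

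If $\Delta_0$ were nontrivial, it would be Zariski dense in the adjoint group. By Burnside's theorem its span over the integers of $k$ would be a lattice in the full matrix algebra. This lattice would be normalized by $\Delta$, whose elements have determinant $1$, and $\Delta$ would be bounded. So $\Delta_0$ is trivial, and $\LL$ comes from an adjoint system $\LL_1$ on $X_1$.

A dominant map has image of finite index on fundamental groups. Hence $\sigma\LL\cong\LL$ implies that $\LL_1$ and its translate by $c$ become isomorphic on a common finite cover of an open subset of $A$.

{\em Step 3}. Over a small ball in $A^\circ$, each sheet of $X_1$ carries a branch of $\LL_1$. A pair of sheets determines a component of $X_1\times_{A^\circ}X_1$. Identify the two branches if they are isomorphic on that component. The isomorphisms are unique, so these identifications are consistent. The direct sum of the distinct branches is a local system $\mathbb M$ on $A^\circ$, and it is unchanged when $X_1$ is replaced by a connected finite cover. By Step 2, $\mathbb M$ is isomorphic to its translate by $c$ on a Zariski open set.

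Only finitely many prime divisors of $A$ have nontrivial local monodromy for $\mathbb M$. Their union is stable under translation by $c$, so it is empty. Thus $\mathbb M$ extends to $A$, whose fundamental group is abelian. This is impossible, because the pull-back of $\mathbb M$ to $X_1$ contains $\LL_1$.
\end{proof}

\begin{Prop}\label{hodge}
An adjoint complex local system with $\sigma\LL\cong\LL$ is a direct summand of a polarizable variation of pure integral Hodge structures.
\end{Prop}

\begin{proof}
Choose (\ref{corr}) so that $p_1^*\LL$ and $p_2^*\LL$ are isomorphic on $Y$, and let $r$ be the rank of $\LL$. Let $\pi'\subset\pi_1(X)$ be a normal subgroup of finite index that lies in both images of $\pi_1(Y)$ and in every subgroup of index at most $r!$. Let $\mathcal Z$ be the set of classes of representations $\rho$ in $SL_r$ that are irreducible on $\pi'$ and satisfy
\[
\operatorname{tr}p_1^*\rho=\operatorname{tr}p_2^*\rho .
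\]
It is a locally closed subvariety of the character variety, defined over $\Q$, and it contains $\LL$.

Let $\rho\in\mathcal Z$. Then $\sigma\rho\cong\rho$, and the Zariski closure of the image is reductive. The weight spaces of the central torus of its identity component are permuted by $\pi_1(X)$, so each is stable under $\pi'$. There is thus only one of them. The torus consists of scalars of determinant $1$, so it is trivial.

Lemma \ref{bounded} now applies to every algebraic point of $\mathcal Z$ at every finite place. So all its traces are algebraic integers. A trace that is nonconstant on a component of $\mathcal Z$ would take all but finitely many algebraic values. Hence $\mathcal Z$ is finite.

By (B), for $\rho\in\mathcal Z$ the path $\rho_t$ stays in $\mathcal Z$ for $t$ near $1$, so it is constant there. Every point of $\mathcal Z$ therefore underlies a complex variation. Since $\mathcal Z$ is stable under Galois conjugation, (C) applies.
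\end{proof}

\begin{proof}[Proof of Theorem \ref{fuchs}]
Let $\F$ be a stable set containing $I$, and let $\LL$ be the largest semisimple quotient of $\g(\F)$. By Lemma \ref{stable}, $\sigma\LL\cong\LL$. The simple factors of $\LL$ are adjoint systems, and each is fixed by a power of $\sigma$. Proposition \ref{hodge}, applied to that power, shows that $\LL$ is a summand of a pure variation.

The entries of a fundamental matrix of $\LL$ thus form a stable set of periods $\F_0$. The algebra $\h=\h(\F_0)$ is semisimple, and $\g(\F_0)\cong\LL$ is a quotient of $\h_\C$. This gives (3), because $\g(I)$ is a quotient of $\g(\F)$. Theorem \ref{main} and Corollary \ref{shimura} give (1) and (2).
\end{proof}

\section{The half-line}\label{sec-half}

In this section $\Phi$ is any algebraic map, holomorphic near a fixed point $x_*$. We say that it {\em converges superlinearly} if its iterates tend to a map $\Pi$ on a neighborhood of $x_*$, with
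\[
\sup|\Phi^k-\Pi|=O(\varepsilon^k)\qquad\text{for every }\varepsilon>0 .
\]
Quadratic convergence is a special case. A function $J$ is {\em computed by} $\Phi$ near $t_*$ if
\[
J(t)=B(\Pi(A(t))),\qquad A(t_*)=x_*,
\]
where the initial data $A$ and the output $B$ are algebraic, and holomorphic at $t_*$ and $x_*$ respectively. A function of one variable is {\em elementary} if it lies in a field obtained from $\C(t)$ by finitely many algebraic, exponential and logarithmic extensions.

\begin{Thm}\label{elem}
An elementary function computed by a superlinearly convergent algebraic iteration is algebraic.
\end{Thm}

\begin{proof}
Take $x_*=0$ and $t_*=0$. By Eisenstein's theorem in several variables, the Taylor coefficients of $\Phi$, $A$ and $B$ lie in a finitely generated ring. Composition with $\Phi$ is a linear operator $T$ on the space of jets of any fixed order. The operators $T^k(T-1)$ tend to zero faster than every geometric progression, so they vanish for large $k$. Each Taylor coefficient of $\Pi$ is thus a coefficient of some $\Phi^k$. Therefore $J$ lies in the field $\B$ of the Appendix, and so does $F:=\C(t,J,J',\dots)$.

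Let $L$ be an elementary tower containing $J$, with $N$ transcendental steps. The $i$-th of these provides $y_i$ and $z_i$ with $y_i'=z_i'/z_i$, where one of the two lies in the preceding field and the other is transcendental over it.

Suppose that $J$ is transcendental. Then the space of K\"ahler differentials $\Omega_{L/F}$ has dimension less than $N$, so the forms $dy_i-dz_i/z_i$ are linearly dependent. They are annihilated by the Lie derivative along $d/dt$. Differentiating a shortest relation with one coefficient equal to $1$ shows that its coefficients $c_i$ are constants.

Write $c_i=\sum_jm_{ij}e_j$, with integers $m_{ij}$ and complex numbers $e_j$ that are linearly independent over $\Q$. Put $y=\sum c_iy_i$ and $w_j=\prod_iz_i^{m_{ij}}$. Then
\[
dy=\sum_je_j\frac{dw_j}{w_j}\ \text{ in }\Omega_{L/F},\qquad\quad y'=\sum_je_j\frac{w_j'}{w_j}.
\]
By \cite[Proposition 4]{ros}, the first relation implies that $y$ and the $w_j$ are algebraic over $F$. By Lemma \ref{closed} we may regard them as elements of $\B$, and by Lemma \ref{nolog} the $w_j$ are constant.

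Choose $j$ so that the $m_{ij}$ are not all zero. Both $\prod_iz_i^{m_{ij}}$ and $\sum_im_{ij}y_i$ are constant. For the largest $i$ with $m_{ij}\neq0$, this makes both $y_i$ and $z_i$ algebraic over the preceding field, a contradiction.
\end{proof}

\begin{Cor}\label{half}
Let $m\ge2$. For polynomials with $\deg Q=m$ and $\deg P\le m-2$, where $Q$ has no zero on $[0,\infty)$, put
\[
I(P,Q):=\int_0^\infty\frac{P(z)}{Q(z)}\,dz .
\]
No superlinearly convergent algebraic iteration computes $I$ near any point $(P_*,Q_*)$.
\end{Cor}

\begin{proof}
By partial fractions, $I$ is elementary on each line through $(P_*,Q_*)$. If an iteration computed it, it would be algebraic on each such line. Write $Q_*=(z+a)(z+b)S$ and $Q_t=(z+a+t)(z+b)S$. Then
\[
I(P_*+tS,Q_t)-I(P_*,Q_t)=t\,\frac{\log(a+t)-\log b}{a+t-b},
\]
which is transcendental.
\end{proof}

\no{\bf Note}. For even integrands the integral is $\pi$ times an algebraic function of the coefficients. By Theorem \ref{elem}, an algebraic family of rational integrands must have an algebraic integral if it is to have an algorithm of this kind.

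\section{Examples}\label{sec-ex}

In this section we apply the results to specific integrals. The negative statements remain true if any number of auxiliary parameters is added, since these do not change the image of $\tau$.

\medskip
\no{\bf Example 1}. Let $I=\oint P\,dz/\sqrt{Q}$ over a nontrivial cycle, with $\deg Q=2p+2$, $\deg P\le p-1$ and all coefficients free. Then $\h=\mathfrak{sp}_{2p}$, so $\check D$ has dimension $p(p+1)/2$, while $\tau$ has rank $2p-1$. A Landen transformation without invariants exists exactly for $p=1$ and $p=2$, the cases of Gauss and Richelot.

\medskip
\no{\bf Example 2}. Multiple integrals of rational functions. Let $Q$ be the general form of degree $d$ in $N$ variables and $P$ the general form of degree $kd-N$, with $k\ge N-1$. Define
\[
I(P,Q):=\int_\gamma\frac{P}{Q^k}\sum_i(-1)^iz_i\,dz_1\wedge\dots\wedge\widehat{dz_i}\wedge\dots\wedge dz_N,
\]
where $\gamma$ is nonzero in $H_{N-1}(\mathbb P^{N-1}\setminus\{Q=0\},\Q)$. The integral is algebraic for $N=2$, for $d=2$ and for $(N,d)=(4,3)$. In all other cases $\h$ is the full orthogonal or symplectic algebra of the primitive cohomology $V$ of $\{Q=0\}$; see \cite{beauville}.

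By Griffiths' theorem the nonzero Hodge numbers of $V$ are the dimensions of the Jacobian ring in the degrees
\[
e,\ e+d,\ \dots,\ N(d-2)-e,\qquad\text{where }0\le e<d,\quad e\equiv-N \pmod d .
\]
For $N$ even, $\h=\Lambda^2V$, and (\ref{types}) requires three degrees and $e=0$. This leaves $(4,4)$ and $(6,3)$. The period maps of quartic surfaces and cubic fourfolds are dominant, of ranks $19$ and $20$.

For $N$ odd, $\h=\operatorname{Sym}^2V$, and (\ref{types}) requires two degrees. This leaves $N=3$ and the pairs $(5,3)$, $(5,4)$, $(7,3)$. These three have $10$, $45$ and $35$ moduli, while $\check D$ has dimension $15$, $465$ and $231$. For plane curves $\tau$ is dominant exactly when the genus is at most $3$. Theorems \ref{main} and \ref{converse} now give the four pairs listed in the Introduction.

\medskip
\no{\bf Example 3}. For the dilogarithm, $\h$ is the Heisenberg algebra and its center has type $(-2,-2)$. So $\operatorname{Li}_2(x_1)$ has no Landen transformation without invariants, whatever the number of variables.

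\medskip
\no{\bf Example 4}. Euler integrals $\int\prod(z-x_i)^{-\mu_i}dz$ with complex exponents are Fuchsian. Suppose that the projective monodromy is Zariski dense in $PGL_r$, with $r\ge2$, and that some local monodromy has two eigenvalues whose ratio is not a root of unity. Local monodromies of an integral variation are quasi-unipotent. So Theorem \ref{fuchs} excludes a Landen transformation without invariants.

\medskip
\no{\bf Example 5}. For the integral of Corollary \ref{half}, $\h$ is abelian of type $(-1,-1)$. The period map is $\tau=(\log(r_j/r_m))_{j<m}$, where the $r_j$ are the roots of $Q$. By Lemma \ref{equiv}, any $\Phi$ with $I\circ\Phi=I$ acts on $\tau$ by an affine map with invertible rational linear part. For instance
\[
(a,b)\mapsto\left(\frac{a+\sqrt{ab}}{2},\ \frac{b+\sqrt{ab}}{2}\right)
\quad\text{preserves}\quad\int_0^\infty\frac{dz}{(z+a)(z+b)}
\]
and halves $\tau$. This iteration, due to Carlson \cite{carlson}, computes the logarithm with linear convergence. The hypothesis on the rate in Theorem \ref{elem} is therefore necessary.

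\appendix
\section{Two lemmas on power series}

Let $\B$ be the set of formal Puiseux series in $t$ whose coefficients lie in some finitely generated subring of $\C$. It is a differential field. The first lemma is a standard extension of Eisenstein's theorem.

\begin{Lem}\label{closed}
The field $\B$ is algebraically closed.
\end{Lem}

\begin{proof}
Let the Puiseux series $f$ be a simple root of a polynomial $S$ over $\B$. After replacing $t$ by a root and multiplying by powers of $t$, we may assume that $f$ and the coefficients of $S$ are power series. Let $ct^e$ be the leading term of $S'(f)$. Write $f=f_0+t^{e+1}h$, with $f_0$ a polynomial and $h(0)=0$. Dividing $S(f)=0$ by $t^{2e+1}$ gives a recursion for the coefficients of $h$ in which only $c$ has to be inverted.
\end{proof}

\begin{Lem}\label{nolog}
Let $y\in\B$ and $w_j\in\B^*$ satisfy $y'=\sum e_jw_j'/w_j$, where the complex numbers $e_j$ are linearly independent over $\Q$. Then the $w_j$ are constant.
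\end{Lem}

\begin{proof}
We may assume that all the series are Laurent series. Let $R$ be a finitely generated ring containing the $e_j$ and the coefficients of $y$ and $w_j^{\pm1}$. Write $tw_j'/w_j=\sum_{n\ge0}b_{j,n}t^n$. The $b_{j,0}$ are integers and $\sum e_jb_{j,0}=0$, so they vanish.

For every prime $p$ we have $b_{j,pn}\equiv b_{j,n}^p$ modulo $pR$. Indeed, $w_j$ is a monomial times a product of factors $1-c_kt^k$ with $c_k\in R$, and the congruence is immediate for each factor. The coefficient of $t^{pn}$ in $ty'$ lies in $pR$. Fixing $n\ge1$ and writing $b_j=b_{j,n}$, we obtain
\begin{equation}\label{cong}
\sum_je_jb_j^p\in pR\qquad\text{for every prime }p .
\end{equation}

Let $W$ be the $\Q$-span of the $e_j$ and $b_j$. There is a homomorphism from $R\otimes\Q$ to a Galois number field $k$ that is injective on $W$. To see this, write $R\otimes\Q$ as a finite extension of a polynomial ring over $\Q$. The norms of the nonzero elements of $W$ are nonzero polynomials of bounded degree. Choose an algebraic point at which no nonzero rational polynomial of that degree vanishes, and lift it to $R\otimes\Q$.

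We may thus assume that the $e_j$ and $b_j$ lie in $k$. By Chebotarev's theorem each $s\in\operatorname{Gal}(k/\Q)$ is the Frobenius element of infinitely many primes. So (\ref{cong}) gives $\sum e_j\,s(b_j)=0$ for every $s$. This says that $\sum e_j\otimes b_j=0$ in $k\otimes_\Q k$, and hence all the $b_j$ vanish.
\end{proof}

\end{document}
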